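\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\law}{\operatorname{law}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Step}[1]{\par\medskip\noindent\textit{#1.}\quad}

\title[Prescribed absolutely continuous spectrum]
{Koopman representations with prescribed absolutely continuous spectrum:
from storage and frequency separation}
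\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which unitary representations of $\Z^a\times\R^b$ with
absolutely continuous spectrum are Koopman representations of
probability-preserving actions. The multiplicity function must be even, and
it must be nonzero on a set of positive measure in every nonempty open set.
There is no other restriction. In particular, there are mixing
transformations and flows with Lebesgue spectrum of each finite
multiplicity, every nonempty subset of $\{1,2,\ldots,\infty\}$ is the set of
spectral multiplicities of a mixing transformation, and an absolutely
continuous maximal spectral type need not be Lebesgue. The proof stores each
missing function in a generator at an arbitrarily small cost in norm and
retrieves it from the orbit of that generator. Interference between stored
functions is removed by a weakly small change of the dynamics which gives
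them disjoint sets of frequencies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Koopman representations and multiplicity functions}

Let $G=\Z^a\times\R^b$ with $a+b\geq1$, and let $(T_x)_{x\in G}$ be a
measurable, measure-preserving action on a standard probability space. Its
\emph{Koopman representation} is $U_xf=f\circ T_x$, acting on the complex
space $L^2_0$ of square-integrable functions of mean zero. The spectral
realization problem asks which unitary representations arise in this way.
We solve it for absolutely continuous spectrum.

Put $\T=\R/\Z$ and $e(t)=\exp(2\pi\mathrm it)$. The dual of $G$ is
$\Gamma=\T^a\times\R^b$, with pairing $x\cdot t\in\T$ and Haar measure
$dt$. We write $|A|$ for the measure of $A\subset\Gamma$. For a Borel
function $m:\Gamma\to\{0,1,2,\ldots,\infty\}$, let $V_m$ be the
representation in which $x$ acts as multiplication by $e(x\cdot t)$ on
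\[
 \bigoplus_{k\geq1}L^2(\{m\geq k\},dt).
\]
Every unitary representation of $G$ on a separable space with absolutely
continuous spectrum is equivalent to some $V_m$, and its
\emph{multiplicity function} $m$ is unique up to null sets. The case
$G=\Z$, $m\equiv1$ is an orbit problem: it asks for a transformation $T$ and
a function $f$ such that $(f\circ T^k)_{k\in\Z}$ is an orthonormal basis of
$L^2_0$.

A Borel set $A\subset\Gamma$ is \emph{symmetric} if $A=-A$, and
\emph{essentially dense} if $|A\cap O|>0$ for every nonempty open set $O$.

\subsection{Earlier work and the extent of the contribution}

The question of simple Lebesgue spectrum is attributed to Banach
\cite{Ulam}. Rokhlin \cite{Rokhlin} asked for an ergodic transformation of a
probability space with Lebesgue spectrum of multiplicity one, or at least of
finite multiplicity. Mathew and Nadkarni \cite{MN} obtained a Lebesgue
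\emph{component} of multiplicity two, and Ageev \cite{Ageev88} and
Lema\'nczyk \cite{Lem} obtained components of every even multiplicity. These
examples also have a singular part. Guenais \cite{Guenais} related simple
Lebesgue components to flat polynomials, and Prikhod'ko \cite{Pri}
constructed flows with simple Lebesgue spectrum. We refer to
\cite{KT,KaL} for the history.

A second line of work asks which subsets of $\N\cup\{\infty\}$ are the sets
of essential values of the multiplicity function of an ergodic
transformation, with no condition on the spectral type. Sets containing $1$
were realized in \cite{KwL}, singletons in \cite{Ageev05}, and sets
containing $2$ in \cite{Dan10}. The survey \cite{Dan13} describes further
families and records the general problem as open.

Our method starts from the storage argument of Oussa \cite{Oussa}, which
constructs frames in the orbit of one vector. There the $n$th basis vector
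is placed in the generator with a tiny amplitude $a_n$, and it is recovered
by combining $a_n^{-2}$ vectors of the orbit. The placements are made one
after another, so that earlier estimates survive. A related device for
translates in $L^p$, $p>2$, appears in \cite{FOSZ}. We keep this scheme of
cheap storage, amplified retrieval and successive placement.

The control of interference has to be replaced. In \cite{Oussa} it comes from
expansion under conjugation, which an abelian group does not have. We use
instead the freedom to change the dynamics. Two other known ideas enter
here. Changing coordinates before perturbing a rotation is the
approximation-by-conjugation idea of Anosov and Katok \cite{AK}.
Lemma~\ref{lem:colour} is an elementary instance of the principle that
pseudorandom weights along pairwise independent linear forms behave as if
they were independent; compare \cite{GT}.

\begin{remark}[What is and is not claimed]
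Solutions of forms of Banach's problem have been announced in preprints,
for example by el Abdalaoui \cite{Abd} in infinite measure. We also recall a
2026 announcement by OpenAI of a smooth example on the three-torus, which we
have not been able to consult. We therefore claim no priority for the single
case $m\equiv1$, and we use none of these works. The contribution is the
classification in Theorem~\ref{thm:main}, with arbitrary multiplicity
function and arbitrary admissible support. We know of no earlier proof of
it, although our knowledge of the latest preprints is incomplete. Our
actions are obtained by a category argument and are not claimed to be
smooth.
\end{remark}

\subsection{Main results}

\begin{theorem}[Absolutely continuous Koopman representations]\label{thm:main}
Let $G=\Z^a\times\R^b$, $a+b\geq1$, and let $m$ be a multiplicity function
which is not almost everywhere zero. Then $V_m$ is unitarily equivalent to
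the Koopman representation of a probability-preserving action of $G$ if and
only if
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $m(-t)=m(t)$ for almost every $t$, and
\item the set $\{m\geq1\}$ is essentially dense.
\end{enumerate}
Every such action is mixing.
\end{theorem}

The following special cases hold in particular for transformations and for
flows.

\begin{corollary}[Lebesgue spectrum with given multiplicities]\label{cor:mult}
For every $N\in\N$ there is a mixing action of $G$ with homogeneous Lebesgue
spectrum of multiplicity $N$. More generally, every nonempty set
$M\subset\N\cup\{\infty\}$ is the set of essential spectral multiplicities
of a mixing action with Lebesgue maximal spectral type.
\end{corollary}

\begin{corollary}[Absolutely continuous but not Lebesgue]\label{cor:thin}
For every $\varepsilon>0$ there is a mixing action of $G$ with simple,
absolutely continuous spectrum carried by a set of measure less than
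$\varepsilon$.
\end{corollary}

\subsection{Structure of the proof}

We construct a stationary process with the covariance prescribed by $m$, in
which every square-integrable function of the process is a limit of affine
functions of it. There are four stages.
\begin{enumerate}[label=\textnormal{\textbf{Step \arabic*.}},leftmargin=*]
\item The covariance is realized inside a nonergodic mixture of torus
rotations (Section~\ref{sec:prelim}).
\item The generators and one target function are approximated by
trigonometric polynomials whose nonzero modes are primitive integer vectors
(Section~\ref{sec:normal}).
\item The law of the rotation vector is reweighted so that the modes assigned
to each generator occupy disjoint sets of frequencies
(Section~\ref{sec:separation}).
\item All the modes are stored in the generators and retrieved by spectral
multipliers (Section~\ref{sec:storage}). Baire's theorem then treats all
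targets at once (Section~\ref{sec:proof}).
\end{enumerate}

\section{Spectral and probabilistic preliminaries}\label{sec:prelim}

\subsection{Spectral measures and reserve sets}

The spectral measure of $f\in L^2$ is defined by
$\langle U_xf,f\rangle=\int e(x\cdot t)\,d\sigma_f(t)$. For a bounded Borel
function $h$ on $\Gamma$, the vector $h(U)f$ lies in the closed span of the
orbit of $f$, and $\langle h(U)f,f\rangle=\int h\,d\sigma_f$. Taking the
supremum over $|h|\leq1$ gives the total variation bound
\begin{equation}\label{eq:tv}
 \|\sigma_f-\sigma_g\|\leq\|f-g\|\,(\|f\|+\|g\|).
\end{equation}

Let $\Gamma_+$ be the set of points whose first coordinate lies in
$(0,\frac12)$ if $a\geq1$, and in $(0,\infty)$ if $a=0$. The sets $\Gamma_+$
and $-\Gamma_+$ are disjoint, and their union has null complement. Storage
will take place in the small sets provided by the next lemma.

\begin{lemma}[Reserve sets]\label{lem:reserve}
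Let $A$ be symmetric and essentially dense, let $q\in\N$, and let $\eta>0$.
There are essentially dense sets $R_1,\ldots,R_q\subset A$ such that the $2q$
sets $\pm R_j$ are pairwise disjoint and have total measure less than $\eta$.
\end{lemma}

\begin{proof}
List as $(j_l,O_l)_{l\geq1}$ all pairs consisting of an index $j\leq q$ and a
nonempty member of a countable base of the topology. Choose sets
$B_l\subset A\cap O_l$ of positive measure, each contained in $\Gamma_+$ or
in $-\Gamma_+$, with $|B_1|<\eta/4$ and $|B_{l+1}|<|B_l|/4$. The set
$B_l'=B_l\setminus\bigcup_{k>l}(B_k\cup-B_k)$ has measure at least
$|B_l|/3$, and the sets $\pm B_l'$ are pairwise disjoint. Take
$R_j=\bigcup_{j_l=j}B_l'$.
\end{proof}

Until the end of Section~\ref{sec:storage}, $m$ satisfies (i) and (ii) of
Theorem~\ref{thm:main}, and we take it to be even everywhere. We fix
symmetric sets $A_1,A_2,\ldots$ of finite measure, possibly empty for
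$i\geq2$, such that
\begin{equation}\label{eq:Ai}
 \sum_{i\geq1}\one_{A_i}=m,\qquad A_1\text{ is essentially dense}.
\end{equation}
To obtain them, take $A_1=R_1\cup-R_1$ from Lemma~\ref{lem:reserve} with
$A=\{m\geq1\}$, and cut each set $\{m-\one_{A_1}\geq k\}$ into bounded
symmetric pieces. Then $V_m$ is equivalent to the multiplication
representation on $\bigoplus_iL^2(A_i)$.

\subsection{Twist systems and models}

Let $\mathcal D$ be a finite or countable set and let $\nu$ be a probability
measure on $\Gamma^{\mathcal D}$. The associated \emph{twist system} is
$\Gamma^{\mathcal D}\times\T^{\mathcal D}$, with the product of $\nu$ and
Haar measure and with the action
\[
 T_x(\omega,\theta)=(\omega,\theta+x\cdot\omega).
\]
The pairing is taken coordinatewise. We call $\omega$ the \emph{velocity} and
$\theta$ the \emph{phase}. A countable product of twist systems is again a
twist system.

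Every $f\in L^2$ has an expansion $f=\sum_nc_n(\omega)e(n\cdot\theta)$ over
the finitely supported $n\in\Z^{\mathcal D}$, which we call \emph{modes}.
The mode $n$ has \emph{frequency} $n\cdot\omega\in\Gamma$, in the sense that
\begin{equation}\label{eq:calculus}
 h(U)f=\sum_nh(n\cdot\omega)c_n(\omega)e(n\cdot\theta),
 \qquad
 \sigma_f=\sum_nn_*\bigl(|c_n|^2\nu\bigr).
\end{equation}
Here $n_*$ denotes the image under $\omega\mapsto n\cdot\omega$. Two
functions with coefficients $c_n$ and $c_n'$ are \emph{separated} if
$c_nc_n'=0$ almost everywhere for every $n$. Their orbits are then
orthogonal, and the spectral measure of their sum is the sum of their
spectral measures.

\begin{definition}
A \emph{model} is a twist system together with pairwise separated real
functions $f_1,f_2,\ldots\in L^2$ such that $\sigma_{f_i}=\one_{A_i}\,dt$.
\end{definition}

In a model, $\sigma_{f_i}$ has no atom at $0$, so the coefficient of the mode
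$0$ in $f_i$ vanishes. Thus
\begin{equation}\label{eq:cov}
 \int f_i=0,\qquad
 \langle U_xf_i,U_yf_k\rangle=\delta_{ik}\int_{A_i}e((x-y)\cdot t)\,dt.
\end{equation}

\begin{example}[Fillers]\label{ex:filler}
Let $L$ be symmetric and of finite measure. Take one phase $\vartheta$ with
velocity uniformly distributed on $L$, or equal to $0$ if $|L|=0$. By
\eqref{eq:calculus}, the function $\sqrt{2|L|}\cos2\pi\vartheta$ has spectral
measure $\one_L\,dt$. We call it the \emph{filler} for $L$. The product of
the filler systems for $A_1,A_2,\ldots$ is a model, so models exist.
\end{example}

\subsection{The error functional}

Write $W_2$ for the quadratic Wasserstein distance. It is a complete metric
on the probability measures on a Euclidean space with finite second moment.
On measures supported in a fixed bounded set it induces weak convergence
\cite[Theorems~6.9 and 6.18]{Villani}.

Fix $I\in\N$, a finite set $Q\subset\{1,\ldots,I\}\times G$, a bounded
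$1$-Lipschitz function $\Psi:\R^Q\to\R$, and a probability measure $\mu_0$ on
$\R^Q$ with finite second moment. For real functions $f_1,\ldots,f_I,g$ in
$L^2$ of a twist system, put $f_Q=(U_xf_i)_{(i,x)\in Q}$ and
\[
 \cE(f,g)=W_2(\law f_Q,\mu_0)+\|\Psi(f_Q)-g\|.
\]
This number depends only on the joint law of $f_Q$ and $g$.

\begin{lemma}[Stability of the error]\label{lem:error}
On a fixed twist system,
\begin{equation}\label{eq:lip}
 |\cE(f,g)-\cE(f',g')|\leq2\sqrt{\#Q}\,\max_{i\leq I}\|f_i-f_i'\|+\|g-g'\|.
\end{equation}
If $f_1,\ldots,f_I,g$ are fixed trigonometric polynomials in $\theta\in\T^d$,
then $\cE(f,g)$ is a weakly continuous function of the velocity law.
\end{lemma}

\begin{proof}
Each of the two terms of $\cE$ changes by at most $\|f_Q-f_Q'\|$ when $f$ is
replaced by $f'$. This gives \eqref{eq:lip}. In the second assertion, $f_Q$
and $g$ are bounded continuous functions of $(\omega,\theta)$.
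\end{proof}

\section{Reduction to primitive modes}\label{sec:normal}

A vector in $\Z^d$ is \emph{primitive} if its coordinates have greatest
common divisor $1$. Two primitive vectors are linearly dependent only if they
agree up to sign.

\begin{example}[Why parallel modes must be avoided]
If $n$ and $2n$ both occur, then the law of the frequency $n\cdot\omega$
determines that of $2n\cdot\omega$. No choice of the velocity law can adjust
the spectra of these two modes separately.
\end{example}

The next proposition removes this obstruction. It also removes the dependence
of the coefficients on $\omega$.

\begin{proposition}[Polynomial normal form]\label{prop:normal}
Let $(f_i)$ be a model, let $I,Q,\Psi$ be as above, put $\mu_0=\law f_Q$, and
let $\delta>0$. There are $d\geq2$, a velocity law $\nu$ with a density in
$C_c(\Gamma^d)$, and real trigonometric polynomials $p_1,\ldots,p_I,g$ on
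$\T^d$ such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item the $p_i$ have mean zero and pairwise disjoint Fourier supports, and
every nonzero mode of $p_1,\ldots,p_I,g$ is primitive;
\item $\|\sigma_{p_i}-\one_{A_i}dt\|<\delta$ for $i\leq I$;
\item $\cE(p,g)<\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $f_1,\ldots,f_I$ and $g=\Psi(f_Q)$, for which the errors in (b)
and (c) are zero. Each operation in Steps 1--3 either preserves the joint law
of all translates of these functions or changes the functions by an
arbitrarily small amount in $L^2$. By \eqref{eq:tv} and \eqref{eq:lip}, the
errors can be kept below $\delta/4$ throughout those steps. We keep the same
names for the modified functions.

\Step{Step 1: make the coefficients simple}
Truncate the expansions to a finite symmetric set of modes. Approximate each
remaining coefficient by a simple function which vanishes wherever the
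coefficient does, keeping the relation $c_{-n}=\overline{c_n}$. We obtain a
partition of the velocity space, up to a null set, into sets
$C_1,\ldots,C_N$ of positive probability such that
\[
 f_i=\sum_{l=1}^N\one_{C_l}(\omega)P_{i,l}(\theta),\qquad
 g=\sum_{l=1}^N\one_{C_l}(\omega)P_{0,l}(\theta).
\]
The $P_{i,l}$ are real trigonometric polynomials in a common set of
$d_0\geq1$ phases. For each $l$, the polynomials $P_{1,l},\ldots,P_{I,l}$ have
mean zero and pairwise disjoint Fourier supports.

\Step{Step 2: turn the index of the cell into a phase}
Let $\nu_l$ be the law of the corresponding $d_0$ velocities, conditioned on
$C_l$. Consider the twist system with phases
$(z,\theta_1,\ldots,\theta_N)\in\T\times(\T^{d_0})^N$ and velocity law
$\delta_0\otimes\nu_1\otimes\cdots\otimes\nu_N$. Partition $\T$ into arcs
$Z_l$ whose lengths are the probabilities of the $C_l$, and replace the
functions by
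\[
 \sum_{l=1}^N\one_{Z_l}(z)P_{i,l}(\theta_l),\qquad 0\leq i\leq I.
\]
The phase $z$ is invariant, so the joint law of the translates is unchanged.

For $i\geq1$, every mode of the new $f_i$ has the form
$(k,0,\ldots,n,\ldots,0)$, where the entry $n\neq0$ in position $l$ is a mode
of $P_{i,l}$. Hence the new $f_i$ have mean zero and disjoint Fourier
supports. They and $g$ depend only on the phases. Truncating their Fourier
series, we may assume that they are real trigonometric polynomials on a torus
$\T^{d_1}$, whose variable we again call $\theta$.

\Step{Step 3: make the modes primitive}
Choose $v\in\T^{d_1}$ such that $n\cdot v\neq0$ for each of the finitely many
nonzero modes $n$ which occur. Add phases $y_1,\ldots,y_M$ of velocity zero,
and compose all functions with the map
\[
 (\theta,y)\longmapsto
 \Bigl(\theta+v\sum_{l=1}^M\one_{[0,1/2)}(y_l),\,y\Bigr).
\]
This map preserves the measure and commutes with the action. It changes
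$e(n\cdot\theta)$ into $e(n\cdot\theta)\prod_lu_n(y_l)$, where $u_n$ equals
$e(n\cdot v)$ on $[0,\frac12)$ and $1$ elsewhere. In particular, the Fourier
supports of the $f_i$ remain disjoint.

For the nonzero modes $n$ in question,
\[
 |u_n|=1,\qquad |\widehat{u_n}(1)|=|e(n\cdot v)-1|/\pi>0.
\]
The squared Fourier coefficients of $e(n\cdot\theta)\prod_lu_n(y_l)$ at the
modes $(n,k)$ with no $k_l$ equal to $1$ have sum
$(1-|\widehat{u_n}(1)|^2)^M$. This tends to zero as $M\to\infty$, and all
other modes $(n,k)$ are primitive. Take $M$ large, and retain only the
constant term and a large finite symmetric set of primitive modes. This gives
polynomials $p_i,g$ satisfying (a), with $d=d_1+M$.

\Step{Step 4: smooth the velocity law}
Conditioning the velocity law on a large compact set changes it little in
total variation. We may therefore assume that it is a compactly supported
measure $\nu_0$ and that the errors are still below $\delta/4$. Let
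$\chi_r\in C_c(\Gamma^d)$ be probability densities whose supports shrink to
$0$. Then $\nu_0*\chi_r\to\nu_0$ weakly, so (c) holds for $\nu=\nu_0*\chi_r$
when $r$ is large.

In the finite sum $\sigma_{p_i}=\sum_n|\widehat{p_i}(n)|^2n_*\nu_0$, each term
is now convolved with an approximate identity. The absolutely continuous
parts of the terms converge in norm. Their singular parts have total mass
less than $\delta/4$, by the bound on the error in (b). Thus the upper limit
of that error is at most $3\delta/4$, and (b) also holds for large $r$.
\end{proof}

\section{Separation of frequencies}\label{sec:separation}

Throughout this section, $d\geq2$, the function $w\in C_c(\Gamma^d)$ is a
probability density, and $n_1,\ldots,n_q\in\Z^d$ are primitive and pairwise
linearly independent. Let $\rho_j\in C_c(\Gamma)$ be the density of
$n_j\cdot\omega$ under $w$. We are also given pairwise disjoint sets
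$J_1,\ldots,J_I\subset\{1,\ldots,q\}$ and numbers $c_j\neq0$ for
$j\in\bigcup_iJ_i$. Put
\begin{equation}\label{eq:tau}
 \tau_i(t)=\sum_{j\in J_i}|c_j|^2\bigl(\rho_j(t)+\rho_j(-t)\bigr).
\end{equation}
This is the spectral density of
$\sum_{j\in J_i}2\operatorname{Re}(c_je(n_j\cdot\theta))$. The aim is to let
each term of the sum account for all of $\tau_i$ on a set of its own.

\subsection{Product weights}

For nonnegative, locally bounded Borel functions
$\phi=(\phi_1,\ldots,\phi_q)$ on $\Gamma$, put
\[
 w_\phi(\omega)=w(\omega)\prod_{l=1}^q\phi_l(n_l\cdot\omega),
\]
and let $\rho_j^\phi$ be the density of $(n_j)_*(w_\phi\,d\omega)$.

Fix $j$. Since $n_j$ is primitive, it is the first row of a matrix in
$\mathrm{GL}_d(\Z)$. This matrix gives measure-preserving coordinates
$\omega=(s,\zeta)\in\Gamma\times\Gamma^{d-1}$ in which
\begin{equation}\label{eq:coords}
 n_j\cdot\omega=s,\qquad
 n_l\cdot\omega=\beta_ls+\gamma_l\cdot\zeta\quad(l\neq j).
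\end{equation}
Here $\beta_l\in\Z$ and $\gamma_l\in\Z^{d-1}$, and $\gamma_l\neq0$ by linear
independence. Consequently, the map $\zeta\mapsto\gamma_l\cdot\zeta$ sends
Haar measure on any compact set to a measure with a bounded, compactly
supported density. In these coordinates,
\begin{equation}\label{eq:marginal}
 \rho_j^\phi=\phi_jD_j,\qquad
 D_j(s)=\int\Phi_j(s,\zeta)\,d\zeta,\qquad
 \Phi_j(\omega)=w(\omega)\prod_{l\neq j}\phi_l(n_l\cdot\omega).
\end{equation}
Note that $D_j$ does not involve $\phi_j$.

\subsection{Random colouring}

\begin{lemma}[Colouring]\label{lem:colour}
There is a sequence of weights $\phi$ and of Borel sets $S_j$,
$j\in\bigcup_iJ_i$, with the following properties. For each nonempty $J_i$,
the sets $S_j$ and $-S_j$, $j\in J_i$, partition $\Gamma$ up to a null set.
Along the sequence, $w_\phi\,d\omega\to w\,d\omega$ weakly, and
\begin{equation}\label{eq:colour}
 \int_{S_j}\bigl||c_j|^2\rho_j^\phi-\tau_i\bigr|\,dt\longrightarrow0
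 \qquad(j\in J_i).
\end{equation}
\end{lemma}

\begin{proof}
\Step{Step 1: choose the probabilities}
For $\kappa>0$ and $j\in J_i$, put
\[
 \lambda_j=\frac{|c_j|^2\rho_j+\kappa}{\tau_i+2\kappa\,\#J_i}.
\]
These functions are continuous and bounded away from zero, and
$\sum_{j\in J_i}(\lambda_j(t)+\lambda_j(-t))=1$. Since
$0\leq|c_j|^2\rho_j\leq\tau_i$,
\begin{equation}\label{eq:kappa}
 \bigl||c_j|^2\rho_j-\lambda_j\tau_i\bigr|
 \leq2\kappa\,\#J_i\,\one_{\{\tau_i>0\}}.
\end{equation}

\Step{Step 2: colour small cells}
Partition $\Gamma_+$ into countably many Borel cells of diameter less than
$1/r$. Attach to the cells independent random variables, uniform on $[0,1)$.
For $t\in\Gamma_+$ and each nonempty $J_i$, divide $[0,1)$ into consecutive
intervals of lengths $\lambda_j(t)$ and $\lambda_j(-t)$, $j\in J_i$, in a
fixed order. Put $\pm t$ in $S_j$ when the variable attached to the cell of
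$t$ falls in the interval corresponding to $\lambda_j(\pm t)$. The partition
property holds by construction, and almost every $t\in\Gamma$ belongs to
$S_j$ with probability $\lambda_j(t)$.

Set $\phi_j=\one_{S_j}/\lambda_j$ for $j\in\bigcup_iJ_i$, and $\phi_j=1$ for
the other indices. These weights have expectation $1$ on $\pm\Gamma_+$, and
for fixed $\kappa$ they are bounded uniformly in $r$. Suppose that finitely
many points of $\pm\Gamma_+$ are pairwise distinct up to sign. Then, for
large $r$, the values of the weights at these points are independent.

\Step{Step 3: compute second moments}
Fix $j$ and put $\Pi(\omega)=\prod_{l\neq j}\phi_l(n_l\cdot\omega)$. With
$\omega=(s,\zeta)$ and $\omega'=(s,\zeta')$,
\[
 \E\|D_j-\rho_j\|_2^2
 =\iiint w(\omega)w(\omega')\,
 \E\bigl[(\Pi(\omega)-1)(\Pi(\omega')-1)\bigr]\,d\zeta\,d\zeta'\,ds.
\]
For almost every $(s,\zeta,\zeta')$, the points $n_l\cdot\omega$ and
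$n_l\cdot\omega'$, $l\neq j$, lie in $\pm\Gamma_+$ and are pairwise distinct
up to sign. Indeed, $(n_l\pm n_k)\cdot\omega\neq0$ almost everywhere when
$l\neq k$, and the same holds for $\omega'$. Moreover, for fixed $\omega$ and
$k\neq j$, we have $n_k\cdot\omega'\neq\pm n_l\cdot\omega$ for almost every
$\zeta'$, because $\gamma_k\neq0$. At each such triple the inner expectation
is zero for large $r$. By dominated convergence, $\E\|D_j-\rho_j\|_2^2\to0$.
The supports lie in a fixed compact set, so also
$\E\|D_j-\rho_j\|_1\to0$.

The same computation, with the full product and two unrelated points
$\omega,\omega'\in\Gamma^d$, shows that
$\E|\int u\,(w_\phi-w)\,d\omega|^2\to0$ for every continuous function $u$.

\Step{Step 4: select the weights}
By \eqref{eq:marginal}, the expectation of the integral in
\eqref{eq:colour} is at most
\[
 \frac{|c_j|^2}{\inf\lambda_j}\,\E\|D_j-\rho_j\|_1
 +\int\bigl||c_j|^2\rho_j-\lambda_j\tau_i\bigr|\,dt.
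\]
Choose $\kappa$ small, using \eqref{eq:kappa}, and then $r$ large. Markov's
inequality gives an outcome for which the integrals in \eqref{eq:colour} and
finitely many prescribed numbers $\int u\,(w_\phi-w)$ are as small as we
wish. Running through a countable dense set of continuous functions on
$\supp w$ gives the required sequence.
\end{proof}

\subsection{Relocation to a reserve}

The frequencies produced by the colouring need not lie in the sets $A_i$,
and the modes outside $\bigcup_iJ_i$ have not yet been given frequencies of
their own. The next lemma moves the unwanted frequencies of one mode into an
essentially dense set. Its point is that the other frequency laws change
little in \emph{norm}, however thin that set is.

\begin{lemma}[Relocation]\label{lem:relocate}
Fix weights $\phi$ and an index $j$. Let $E$ and $R'$ be disjoint Borel sets,
with $R'$ essentially dense. There are weights $\phi^r$, differing from
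$\phi$ only in the $j$th entry, such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\phi_j^r=0$ outside $E\cup R'$, and $\rho_j^{\phi^r}=\rho_j^\phi$
on $E$;
\item $w_{\phi^r}\,d\omega\to w_\phi\,d\omega$ weakly;
\item $\|\rho_l^{\phi^r}-\rho_l^\phi\|_1\to0$ for every $l\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $\Gamma$ into cubes $B$ of side $1/r$ and put
\[
 \phi_j^r=\phi_j\one_E+\sum_B
 \Bigl(\int_{B\setminus E}\phi_j\Bigr)\frac{\one_{B\cap R'}}{|B\cap R'|}.
\]
This function is locally bounded, and (a) follows from \eqref{eq:marginal}.
The nonnegative functions $\phi_j^r$ and $\phi_j$ have the same integral over
each cube. Uniform continuity therefore gives
\begin{equation}\label{eq:banach}
 \Bigl\|\int(\phi_j^r-\phi_j)(s)\,Y(s)\,ds\Bigr\|\longrightarrow0
\end{equation}
for every continuous, compactly supported function $Y$ from $\Gamma$ to a
Banach space.

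We claim that $s\mapsto\Phi_j(s,\cdot)$ is such a function, with values in
$L^1(\Gamma^{d-1})$. The factor $w$ is uniformly continuous and compactly
supported. Each other factor $\phi_l(\beta_ls+\gamma_l\cdot\zeta)$ is locally
bounded. It depends continuously on $s$ in $L^1_{\mathrm{loc}}(d\zeta)$, by
the observation following \eqref{eq:coords} and the continuity of translation
in $L^1_{\mathrm{loc}}(\Gamma)$. This proves the claim.

Taking $Y(s)=\int u(s,\zeta)\Phi_j(s,\zeta)\,d\zeta$ in \eqref{eq:banach},
with $u$ continuous, gives (b). For (c), let $Y(s)\in L^1(\Gamma)$ be the
density of the image of $\Phi_j(s,\zeta)\,d\zeta$ under
$\zeta\mapsto\beta_ls+\gamma_l\cdot\zeta$. Taking the image under
$\zeta\mapsto\gamma_l\cdot\zeta$ is a contraction from $L^1(\Gamma^{d-1})$ to
$L^1(\Gamma)$, and translation by $\beta_ls$ is strongly continuous. Hence
$Y$ is continuous. Since $\rho_l^\phi=\int\phi_j(s)Y(s)\,ds$, and likewise
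for $\phi^r$, assertion (c) follows from \eqref{eq:banach}.
\end{proof}

\begin{proposition}[Frequency separation]\label{prop:separate}
Let $R_1,\ldots,R_q$ be essentially dense, with the sets $\pm R_j$ pairwise
disjoint, and put $R=\bigcup_j(R_j\cup-R_j)$. There is a sequence of
probability measures $\nu^*$ on $\Gamma^d$, converging weakly to
$w\,d\omega$, and of Borel sets $E_1,\ldots,E_q$, such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item for each nonempty $J_i$, the sets $\pm E_j$, $j\in J_i$, partition
$A_i\setminus R$ up to a null set, while $E_j=\emptyset$ for
$j\notin\bigcup_iJ_i$;
\item $(n_j)_*\nu^*$ has a bounded density $\rho_j^*$ which vanishes outside
$E_j\cup R_j$;
\item $\int_{E_j}\bigl||c_j|^2\rho_j^*-\tau_i\bigr|\,dt\to0$ for $j\in J_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a term of the sequence in Lemma~\ref{lem:colour}. Put
$E_j=(S_j\cap A_i)\setminus R$ for $j\in J_i$, and $E_j=\emptyset$ for the
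other indices. Since $A_i$ and $R$ are symmetric, (a) holds.

Apply Lemma~\ref{lem:relocate} successively for $j=1,\ldots,q$, with $E=E_j$
and $R'=R_j$. At the end each $\phi_j$, and hence each $\rho_j^\phi$,
vanishes outside $E_j\cup R_j$. The restriction of $\rho_j^\phi$ to $E_j$ is
unchanged by the $j$th application, and it changes arbitrarily little in
$L^1$ in each of the others. The measure $w_\phi\,d\omega$ also changes
arbitrarily little in the weak topology. We let these changes tend to zero
along the sequence. The total masses then tend to $1$, and normalizing the
measures gives $\nu^*$.
\end{proof}

\section{The storage construction}\label{sec:storage}

For a model $(f_i)$, let $\mathcal L(f)$ be the closed complex span of the
constants and the functions $U_xf_i$, $i\in\N$, $x\in G$. The next theorem
brings one nonlinear function of the process close to this space. The
covariance is preserved exactly.

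\begin{theorem}[Storage of one target]\label{thm:storage}
Let $(f_i)$ be a model, let $Q\subset\N\times G$ be finite and nonempty, let
$\Psi:\R^Q\to\R$ be bounded and $1$-Lipschitz, and let $\varepsilon>0$. There
is a model $(f_i^*)$ such that
\[
 W_2(\law f_Q^*,\law f_Q)<\varepsilon,\qquad
 \operatorname{dist}\bigl(\Psi(f_Q^*),\mathcal L(f^*)\bigr)<\varepsilon.
\]
\end{theorem}

\begin{proof}
Choose $I$ with $Q\subset\{1,\ldots,I\}\times G$, put $\mu_0=\law f_Q$, and
choose $\delta>0$ with $\delta+2\sqrt{5\delta\,\#Q}<\varepsilon$.

\Step{Step 1: pass to the normal form}
Take $\nu=w\,d\omega$ and $p_1,\ldots,p_I,g$ from
Proposition~\ref{prop:normal}. Choose pairwise linearly independent primitive
vectors $n_1,\ldots,n_q$ such that every nonzero mode of these polynomials is
one of the $\pm n_j$. Let $J_i=\{j:\widehat{p_i}(n_j)\neq0\}$. For
$j\in J_i$, put $c_j=\widehat{p_i}(n_j)$ and $u_j=c_j/|c_j|$. Put $u_j=1$ for
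the other indices. With $\tau_i$ as in \eqref{eq:tau}, we have
$\sigma_{p_i}=\tau_i\,dt$, and so
\begin{equation}\label{eq:close}
 \|\tau_i-\one_{A_i}\|_1<\delta,\qquad \|p_i\|^2=\int\tau_i\,dt.
\end{equation}
The norm of $p_i$ does not depend on the velocity law.

\Step{Step 2: allot the frequencies}
The functions $\tau_i$ are bounded. By Lemma~\ref{lem:reserve}, we can choose
reserve sets $R_1,\ldots,R_q\subset A_1$ such that
$\int_R\sqrt{\tau_i}<\delta$ for $i\leq I$, where
$R=\bigcup_j(R_j\cup-R_j)$. Apply Proposition~\ref{prop:separate}. The
inequality $|\sqrt s-\sqrt t|^2\leq|s-t|$ and the Cauchy--Schwarz inequality
show that, along its sequence,
\[
 \int_{E_j}\Bigl||c_j|\sqrt{\rho_j^*}-\sqrt{\tau_i}\Bigr|\,dt
 \leq|A_i|^{1/2}
 \Bigl(\int_{E_j}\bigl||c_j|^2\rho_j^*-\tau_i\bigr|\,dt\Bigr)^{1/2}
 \longrightarrow0 .
\]
Since $\tau_i$ is even, Proposition~\ref{prop:separate}(a) gives
$2\sum_{j\in J_i}\int_{E_j}\sqrt{\tau_i}=\int_{A_i\setminus R}\sqrt{\tau_i}$.
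Both sides are zero if $J_i$ is empty. We can therefore fix a term $\nu^*$
of the sequence for which
\begin{equation}\label{eq:overlap}
 2\sum_{j\in J_i}|c_j|\int_{E_j}\sqrt{\rho_j^*}\,dt
 \geq\int_{A_i}\sqrt{\tau_i}\,dt-2\delta\qquad(i\leq I).
\end{equation}
By Lemma~\ref{lem:error}, we may also assume that $\cE(p,g)<\delta$ for the
velocity law $\nu^*$.

Divide the set $\{\rho_j^*>0\}$ among the generators as follows. Its part in
$E_j$ goes to the index $i$ with $j\in J_i$, and its part in $R_j$ goes to the
index $1$. Let $B_{i,j}$ be the set assigned in this way to $i\in\N$. Up to
null sets, these sets have two properties:
\begin{enumerate}[label=\textnormal{(B\arabic*)}]
\item for fixed $j$, the sets $B_{i,j}$ partition $\{\rho_j^*>0\}$;
\item for fixed $i$, the $2q$ sets $\pm B_{i,j}$ are pairwise disjoint subsets
of $A_i$.
\end{enumerate}

\Step{Step 3: store the modes}
On the twist system with velocity law $\nu^*$, define
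\[
 F_{i,j}(\omega,\theta)
 =u_j\,\frac{\one_{B_{i,j}}}{\sqrt{\rho_j^*}}(n_j\cdot\omega)\,
 e(n_j\cdot\theta),
\]
where the quotient is zero outside $B_{i,j}$. By \eqref{eq:calculus}, the
spectral measures of $F_{i,j}$ and $\overline{F_{i,j}}$ are
$\one_{B_{i,j}}dt$ and $\one_{-B_{i,j}}dt$. Let
$L_i=A_i\setminus\bigcup_j(B_{i,j}\cup-B_{i,j})$. Form the product with the
filler systems for all the $L_i$, and put
\begin{equation}\label{eq:store}
 f_i^*=\sum_{j=1}^q\bigl(F_{i,j}+\overline{F_{i,j}}\bigr)
 +\sqrt{2|L_i|}\cos2\pi\vartheta_i .
\end{equation}
These functions are real. They are pairwise separated by (B1), and
$\sigma_{f_i^*}=\one_{A_i}dt$ by (B2). Thus $(f_i^*)$ is a model.

\Step{Step 4: retrieve the modes}
Let $h_{i,j}=\overline{u_j}\sqrt{\rho_j^*}\,\one_{B_{i,j}}$. By (B2) and the
definition of $L_i$, the operator $h_{i,j}(U)$ annihilates every summand in
\eqref{eq:store} other than $F_{i,j}$. Hence
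$h_{i,j}(U)f_i^*=\one_{B_{i,j}}(n_j\cdot\omega)e(n_j\cdot\theta)$. We have
$\rho_j^*(n_j\cdot\omega)>0$ for $\nu^*$-almost every $\omega$, so (B1) gives
the exact identity
\begin{equation}\label{eq:retrieve}
 e(n_j\cdot\theta)=\sum_{i\leq I}h_{i,j}(U)f_i^*\in\mathcal L(f^*).
\end{equation}
The space $\mathcal L(f^*)$ contains the constants and is closed under
complex conjugation. Therefore $g\in\mathcal L(f^*)$.

\Step{Step 5: estimate the cost}
Let $i\leq I$. Orthogonality of distinct modes gives
\[
 \langle f_i^*,p_i\rangle
 =2\sum_{j\in J_i}|c_j|\int_{B_{i,j}}\sqrt{\rho_j^*}\,dt
 \geq2\sum_{j\in J_i}|c_j|\int_{E_j}\sqrt{\rho_j^*}\,dt .
\]
Combining this with $\|f_i^*\|^2=|A_i|$, \eqref{eq:close} and
\eqref{eq:overlap}, we find
\[
 \|f_i^*-p_i\|^2
 \leq\int\bigl(\one_{A_i}-\sqrt{\tau_i}\bigr)^2dt+4\delta
 \leq\|\one_{A_i}-\tau_i\|_1+4\delta<5\delta .
\]
By \eqref{eq:lip}, $\cE(f^*,g)<\delta+2\sqrt{5\delta\,\#Q}<\varepsilon$.
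Since $g\in\mathcal L(f^*)$, both assertions follow.
\end{proof}

\begin{remark}[Small amplitude and full retrieval]
Suppose that $n_j$ occurs in $g$ but in none of the $p_i$. This mode is stored
in $f_1^*$ with norm $\|F_{1,j}\|\leq|R_j|^{1/2}$, which is as small as we
wish. Nevertheless \eqref{eq:retrieve} recovers it with a multiplier of
$L^2$ norm one. For $G=\Z$, that is a combination of orbit vectors whose
coefficients have $\ell^2$ norm one. This is the counterpart of the balance
between amplitude and number of repetitions in \cite{Oussa}.
\end{remark}

\section{Realization of the spectrum and final remarks}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Absolutely continuous spectrum implies mixing, by the Riemann--Lebesgue
lemma. Steps 1--4 prove that (i) and (ii) are sufficient, and Step 5 proves
that they are necessary.

\Step{Step 1: a complete space of processes}
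Put $G_0=\Z^a\times\mathbb Q^b$ and $\Omega=\R^{\N\times G_0}$, with
coordinates $X_{i,x}$. Let $Q_1\subset Q_2\subset\cdots$ be finite sets
exhausting $\N\times G_0$. On the probability measures on $\Omega$ with
square-integrable coordinates, use the metric
\[
 \sum_{k\geq1}2^{-k}\min\{1,W_2(\mu_{Q_k},\mu'_{Q_k})\},
\]
where $\mu_Q$ is the marginal on $\R^Q$. This metric is complete, by the
completeness of $W_2$ and Kolmogorov's extension theorem.

Let $\mathcal M$ be the closure of the set of laws of
$(U_xf_i)_{i\in\N,\,x\in G_0}$, where $(f_i)$ ranges over all models. It is
nonempty by Example~\ref{ex:filler}. Convergence in $W_2$ preserves first and
second moments. Hence every $\mu\in\mathcal M$ is invariant under the shift
action of $G_0$, and its coordinates have the means and covariances
\eqref{eq:cov}.

\Step{Step 2: store all targets}
Consider the countably many functions $\cos\ell$ and $\sin\ell$, where $\ell$
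is a rational linear combination of finitely many coordinates. Multiply each
by a positive constant to make it $1$-Lipschitz. For every $\mu$, these
functions span a dense subspace of $L^2(\mu)$, by uniqueness of Fourier
transforms.

For such a function $\Psi$ and $k\in\N$, let $\mathcal O(\Psi,k)$ be the set
of $\mu\in\mathcal M$ such that $\|\Psi-\ell'\|_{L^2(\mu)}<1/k$ for some
affine function $\ell'$ of finitely many coordinates. This set is open,
because the $L^2$ norm of a Lipschitz function is continuous with respect to
$W_2$.

It is also dense. Given a model, apply Theorem~\ref{thm:storage} with
$\varepsilon<1/k$ and with $Q=Q_l$, where $l$ is so large that $\Psi$ depends
only on the coordinates in $Q_l$. The map $x\mapsto U_xf_i^*$ is continuous,
so the translates with $x\in G_0$ and the constants span $\mathcal L(f^*)$.
Thus the law of the new model lies in $\mathcal O(\Psi,k)$. Its distance from
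the law of the given model is at most $\varepsilon+2^{-l}$.

By Baire's theorem, some $\mu\in\mathcal M$ belongs to every
$\mathcal O(\Psi,k)$. For this measure the coordinates $X_{i,x}$ span
$L^2_0(\mu)$.

\Step{Step 3: identify the representation}
Send $X_{i,x}$ to the function $e(x\cdot t)$ in the $i$th summand of
$\bigoplus_iL^2(A_i)$. By \eqref{eq:cov} and Step 2, this extends to an
isometry defined on all of $L^2_0(\mu)$. It is onto, because the characters
from the dense subgroup $G_0$ span each $L^2(A_i)$. By \eqref{eq:Ai}, the
Koopman representation of the shift is therefore equivalent to $V_m|_{G_0}$.
If $b=0$, then $G_0=G$ and sufficiency is proved.

\Step{Step 4: extend to continuous time}
If $b>0$, transport $V_m$ to $L^2_0(\mu)$ and let it fix the constants. We
obtain a strongly continuous representation $U$ of $G$ on $L^2(\mu)$. Each
$U_x$, and its inverse, is a strong limit of Koopman operators of shifts. It
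therefore maps indicators to indicators, preserving measures and
intersections, and so defines an automorphism of the measure algebra.

Mackey's point realization theorem \cite{Mackey} states that a continuous
action of a second-countable locally compact group on a separable probability
algebra is induced by a measurable action on a standard probability space.
The resulting action has Koopman representation $V_m$.

\Step{Step 5: necessity}
Suppose that $V_m$ is a Koopman representation. Complex conjugation is an
antiunitary map commuting with every $U_x$. It carries the spectral subspace
of a set $B$ onto that of $-B$, so $m$ is even.

Let $\Sigma$ be the union of $\{0\}$ and the support of
$\one_{\{m\geq1\}}dt$. By \eqref{eq:tv}, it is the closure of the union of
the supports of the measures $\sigma_f$, $f\in L^\infty$. For bounded $f,g$
and fixed $y\in G$, mixing gives
\[
 \langle U_y(f\,U_xg),f\,U_xg\rangle
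 =\int(\overline f\,U_yf)\;U_x(\overline g\,U_yg)
 \longrightarrow\langle U_yf,f\rangle\langle U_yg,g\rangle
 \qquad(x\to\infty).
\]
By L\'evy's continuity theorem, $\sigma_f*\sigma_g$ is a weak limit of
measures supported in $\Sigma$. Hence $\Sigma+\Sigma\subset\Sigma$. Being
symmetric, $\Sigma$ is a closed subgroup. It has positive measure, so it is
open, and it equals $\Gamma$ because $\Gamma$ is connected. Since $0$ is not
an isolated point, (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:mult} and \ref{cor:thin}]
For Corollary~\ref{cor:mult}, partition $\Gamma$ into symmetric sets of
positive measure indexed by $M$, and let $m$ equal $k$ on the set with index
$k$. For Corollary~\ref{cor:thin}, take $m=\one_{R_1\cup-R_1}$, with $R_1$
given by Lemma~\ref{lem:reserve} for $A=\Gamma$ and $\eta=\varepsilon$.
Theorem~\ref{thm:main} applies in both cases.
\end{proof}

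\begin{remark}[Where ergodicity comes from]
The approximating twist systems need not be ergodic, because their velocities
are invariant. Step 2 of Proposition~\ref{prop:normal} turns invariant
functions into functions of a new phase, which are then stored like any other
target. Mixing of the limit is deduced only at the end, from its spectrum.
\end{remark}

\begin{remark}[Where absolute continuity is used]
The smoothing in Proposition~\ref{prop:normal} changes absolutely continuous
spectral measures little in total variation, but it destroys singular ones.
The argument therefore leaves the realization problem for singular spectral
types open.
\end{remark}

\end{document}
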